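\documentclass[12pt, a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{\sc On the size of the group generated by the line $\theta+\F_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\theta$ be an element of degree $n\ge 2$ over the prime field
$\F_p,$ and let $G_\theta$ be the multiplicative group generated by
the line $\theta+\F_p.$ By Weil's bound, $G_\theta=\F_{p^n}^*$ if
$n<p^{1/2}+1.$ We prove that
$$
|G_\theta|=p^{(1+o(1))n}
$$
in the whole range $n=o(p).$ This follows from a general estimate:
modulo a squarefree polynomial of degree $n,$ any $s\ge\max\{n,3\}$
distinct invertible monic linear polynomials generate a group of order
at least
$$
c^n\,(s/\log s)^{ns/(n+s)}.
$$
As an application, for every $\varepsilon>0$ we give infinitely many
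finite fields $\F_Q$ with an explicit list of $O(\varepsilon^{-2})$
elements, one of which has order at least $Q^{1-\varepsilon}.$
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime and let $\theta$ be an element of degree
$n\ge 2$ over $\F_p.$ Denote by $G_\theta$ the subgroup of
$\F_{p^n}^*$ generated by the line
$$
\theta+\F_p=\{\theta+a:\, a\in \F_p\}.
$$
Its index is the number of connected components of Chung's
graph~\cite{Chu}, in which $y\in\F_{p^n}^*$ is joined to all the
elements $y(\theta+a).$ Weil's theorem gives, for every nontrivial
multiplicative character $\chi$ of $\F_{p^n},$
$$
\Bigl|\sum_{a\in \F_p}\chi(\theta+a)\Bigr|\le (n-1)p^{1/2};
$$
see Katz~\cite{Kat}. Hence $G_\theta=\F_{p^n}^*$ when $n<p^{1/2}+1.$
Wan~\cite{Wan} asked when the line generates the whole group, and
showed that it need not do so once $n$ exceeds a constant multiple of
$p/\log p.$ The number of components of these and related graphs was
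studied by Lu, Wan, Wang and Zhang~\cite{LWWZ}.

For $n>p^{1/2}+1$ Weil's bound is trivial, and even the order of
magnitude of $\log|G_\theta|$ is in question. This is a case of a more
general problem, which Voloch~\cite{Vol} considered in connection with
the primality test of Agrawal, Kayal and Saxena~\cite{AKS}. Given
$h\in\F_p[x]$ of degree $n$ and a set $A\subset \F_p$ of $s$ elements
with $h(-a)\ne 0$ for $a\in A,$ how large is the subgroup
$$
G(h,A)=\langle x+a:\, a\in A\rangle\subset (\F_p[x]/(h))^*\,?
$$
Distinct monic polynomials of degree $n$ are incongruent modulo $h,$
so for $s\ge n$ we have
\begin{equation}
\label{eqn:trivial}
|G(h,A)|\ge \binom{s+n-1}{n}\ge \Bigl(\frac{s}{n}\Bigr)^n.
\end{equation}
This argument has been refined by allowing negative exponents and by
using the polynomial $abc$ theorem, see Voloch~\cite{Vol} and
Bernstein~\cite{Ber}. The refinements gain a factor $e^{O(n)}.$ Thus,
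for $n=p^{\gamma+o(1)}$ with $1/2<\gamma\le 1,$ they give
$$
|G_\theta|\ge p^{(1-\gamma+o(1))n},
$$
and we know of no better exponent in the literature.

Our main result removes the loss of $n^n$ in~\eqref{eqn:trivial}, up
to factors of smaller order, as soon as $s/n$ is large.

\begin{theorem}
\label{thm:main} There is an absolute constant $c>0$ with the
following property. Let $h\in \F_p[x]$ be squarefree of degree
$n\ge 1,$ and let $A\subset \F_p$ be a set of $s\ge \max\{n,3\}$
elements such that $h(-a)\ne 0$ for $a\in A.$ Then
$$
|G(h,A)|\ge c^n\Bigl(\frac{s}{\log s}\Bigr)^{ns/(n+s)}.
$$
\end{theorem}

For lines this gives the following statement.

\begin{theorem}
\label{thm:line} Let $\theta$ have degree $n$ over $\F_p,$ where
$2\le n\le p.$ Then, with an absolute constant $C,$
$$
[\F_{p^n}^*:G_\theta]\le \bigl(C\,p^{n/p}\log p\bigr)^n.
$$
Moreover, every subgroup $H$ of $\F_{p^n}^*$ satisfies
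$$
|H\cap(\theta+\F_p)|\ll \bigl(n+|H|^{1/n}\bigr)\log p.
$$
\end{theorem}

In particular, if $n=o(p),$ then, uniformly in $\theta,$
$$
|G_\theta|=p^{(1+o(1))n}.
$$
This determines the exponent of $|G_\theta|$ throughout the range
$n=o(p).$ We do not decide for which $n$ the index is exactly $1.$ The
second estimate of Theorem~\ref{thm:line} should be compared with the
bound $n|H|^{1/n}$ that follows from~\eqref{eqn:trivial}: up to a
logarithm, the product is replaced by the sum.

Lower bounds for $|G(h,A)|$ are also a standard source of explicit
elements of large order. In Kummer extensions of degree $n$ the known
constructions give elements whose order is provably at least
exponential in $n,$ see Cheng~\cite{Che} and Popovych~\cite{Pop}. For
a field of $Q=p^n$ elements with $n$ comparable to $p,$ these bounds
have the size $Q^{O(1/\log\log Q)}.$ In another direction,
Shoup~\cite{Sho} constructs a list of $(np)^{O(1)}$ elements that
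contains a primitive one. Theorem~\ref{thm:main} shows that a list of
bounded length suffices to find an element which is nearly primitive.

\begin{theorem}
\label{thm:order} Let $r\ge 3$ be a fixed integer and let
$p\equiv 1\pmod r$ be a sufficiently large prime. Put $n=(p-1)/r,$ let
$g$ be a primitive root modulo $p,$ and let $\theta^n=g.$ Then the
field $\F_p(\theta)$ has $Q=p^n$ elements, and at least one of the
elements
$$
\beta_t=\prod_{j=0}^{r-1}(\theta+g^j)^{t^j},\qquad t=1,2,\ldots,r^2,
$$
has multiplicative order at least $Q^{1-2/r}.$
\end{theorem}

The proof of Theorem~\ref{thm:main} uses the method of interpolation
with hidden derivatives, introduced by Brakensiek, Chen, Putterman,
Zhang and Zheng~\cite{BCPZZ} for list decoding of Reed--Solomon codes.
The connection between list decoding and products of linear
polynomials modulo $h$ is due to Cheng and Wan~\cite{CW}. We make two
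changes. First, we count the characters of $G(h,A)$ instead of its
elements. This exchanges the roles of $A$ and of the roots of $h,$ and
leads to polynomials with few zeros of very large multiplicity.
Second, we interpolate in the logarithmic derivatives of these
polynomials. A zero whose multiplicity can take $E$ values then costs
an amount proportional to $\log E.$

Throughout, $K$ denotes an algebraic closure of $\F_p,$ and logarithms
are natural.

\section{Proof of Theorem~\ref{thm:main}}

Let $\theta_1,\ldots,\theta_n\in K$ be the roots of $h.$ They are
distinct, and $a+\theta_i\ne 0$ for all $a\in A$ and all $i.$ For a
positive integer $E$ put
$$
\mathcal{B}=\{0,1,\ldots,E-1\}^n.
$$
To a vector $\nu\in\mathcal{B}$ we attach the functions
$$
f=f_\nu=\prod_{i=1}^n(x+\theta_i)^{\nu_i},\qquad
g_j=g_{j,\nu}=\sum_{i=1}^n\frac{\nu_i}{(x+\theta_i)^j}\quad (j\ge 1).
$$
They satisfy
\begin{equation}
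\label{eqn:derivatives} f'=fg_1,\qquad g_j'=-jg_{j+1}.
\end{equation}

The first lemma says that all the $f_\nu$ with prescribed values on
$A$ satisfy a common differential equation. Recall that $n\le s\le p.$

\begin{lemma}
\label{lem:equation} Let $d,E,\sigma$ be positive integers such that
\begin{equation}
\label{eqn:parameters}
d<p,\qquad \log\sigma\ge 11+\frac{n}{s}\log E,\qquad \sigma nE\le sd.
\end{equation}
Let $c_a\in K$ be given for $a\in A,$ and put
$$
\mathcal{L}=\{\nu\in\mathcal{B}:\, f_\nu(a)=c_a\ \text{ for all }
a\in A\}.
$$
Then there is a nonzero polynomial $\Phi\in K[x,Y_0,\ldots,Y_d],$ of
degree less than $\sigma$ in $Y_0$ and less than $d$ in each of
$Y_1,\ldots,Y_d,$ such that
\begin{equation}
\label{eqn:ode} \Phi(x,f_\nu,g_{1,\nu},\ldots,g_{d,\nu})=0
\end{equation}
in $K(x)$ for every $\nu\in\mathcal{L}.$
\end{lemma}

\begin{proof}
Give the variable $Y_j$ weight $j$ for $1\le j\le d,$ and give an
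additional variable $Z$ weight $d+1.$ For an integer $w,$ let $u(w)$
be the number of monomials in $Y_1,\ldots,Y_d$ of weight at most $w.$
Let $u_0(w)$ count those among them in which all exponents are less
than $d,$ and let $u_1(w)$ count the monomials in $Y_1,\ldots,Y_d,Z$
of weight at most $w.$ These numbers vanish for $w<0.$ Put
$$
k=\lfloor d\log\sigma\rfloor,\qquad \ell=\lceil d\log E\rceil,\qquad
L=8sd.
$$
We look for $\Phi$ in the form
$$
\Phi=\sum_{b=0}^{\sigma-1}Y_0^b\,\Phi_b(x,Y_1,\ldots,Y_d),
$$
where each $\Phi_b$ has degree less than $L$ in $x,$ degree less than
$d$ in every $Y_j,$ and weight at most $w.$ There are $\sigma Lu_0(w)$
unknown coefficients. We impose two kinds of homogeneous linear
conditions on them, and choose $w$ afterwards. For $\nu\in\mathcal{L}$
denote the left hand side of~\eqref{eqn:ode} by $\Psi_\nu.$

\medskip
\noindent{\it Conditions at a point $a\in A.$} Write
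$$
\prod_{i=1}^n\Bigl(1-\frac{T}{x+\theta_i}\Bigr)^{-\nu_i}
=\sum_{m\ge 0}b_mT^m.
$$
The coefficients $b_m\in K(x)$ are regular at $a.$ Logarithmic
differentiation with respect to $T$ gives
$$
b_0=1,\qquad mb_m=g_1b_{m-1}+g_2b_{m-2}+\ldots+g_mb_0.
$$
Since $d<p,$ it follows that $b_m=H_m(g_1,\ldots,g_m)$ for $m\le d,$
where $H_m$ is a polynomial of weight $m$ that does not depend on
$\nu.$ Now put $t=x-a$ and substitute $T=t,$ which is legitimate in
$K[[t]].$ The product becomes $f(x)/f(a).$ Hence, for
$\nu\in\mathcal{L},$
\begin{equation}
\label{eqn:taylor}
f=c_a\Bigl(\sum_{m=0}^dH_m(g_1,\ldots,g_m)t^m+\zeta\, t^{d+1}\Bigr),
\end{equation}
where the function $\zeta$ is regular at $a.$ This is the
multiplicative form of the reverse Taylor expansion of~\cite{BCPZZ}.

Accordingly, substitute into $\Phi$
$$
x=a+t,\qquad
Y_0=c_a\Bigl(\sum_{m=0}^dH_m(Y_1,\ldots,Y_m)t^m+Zt^{d+1}\Bigr).
$$
The coefficient of $t^m$ in the result is a polynomial in
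$Y_1,\ldots,Y_d,Z$ of weight at most $w+m.$ We require it to vanish
identically for $0\le m<k.$ This amounts to at most
$\sum_{m=0}^{k-1}u_1(w+m)$ conditions. By~\eqref{eqn:taylor}, they
ensure that every $\Psi_\nu$ vanishes at $a$ to order at least $k.$

\medskip
\noindent{\it Conditions at a point $-\theta_i.$} For each
$e\in\{0,\ldots,E-1\}$ and each $b<\sigma,$ substitute into $\Phi_b$
$$
x=-\theta_i+t,\qquad Y_j=et^{-j}+R_j\quad (1\le j\le d),
$$
where $R_j$ is a new variable of weight $j.$ In the resulting Laurent
polynomial in $t,$ the coefficient of $t^{-m}$ is a polynomial in
$R_1,\ldots,R_d$ of weight at most $w-m.$ We require it to vanish
identically for all $m>\ell.$ This amounts to at most
$E\sigma\sum_{m>\ell}u(w-m)$ conditions. If $\nu_i=e,$ then $f$ and
all the functions $g_j-e(x+\theta_i)^{-j}$ are regular at $-\theta_i.$
So these conditions ensure that every $\Psi_\nu$ has a pole of order
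at most $\ell$ at $-\theta_i.$

\medskip
\noindent{\it Choice of $w.$} The total number of conditions is at
most
$$
N(w)=s\sum_{m=0}^{k-1}u_1(w+m)+nE\sigma\sum_{m>\ell}u(w-m).
$$
Let $z=\exp(-1/d)$ and
$$
U=\sum_{w\in\mathbb{Z}}u(w)z^w=\frac{1}{1-z}\prod_{j=1}^d\frac{1}{1-z^j}.
$$
Then
$$
\sum_{w\in\mathbb{Z}}u_0(w)z^w=U\prod_{j=1}^d(1-z^{jd})\ge
U\Bigl(1-\sum_{j\ge1}\exp(-j)\Bigr)>\frac{2}{5}\,U,
$$
$$
\sum_{w\in\mathbb{Z}}u_1(w)z^w=\frac{U}{1-z^{d+1}}<2U.
$$
Since $z^{-1}-1\ge 1/d,$ we also have
$$
\sum_{m=0}^{k-1}z^{-m}\le dz^{-k}\le d\sigma,\qquad
\sum_{m>\ell}z^m\le dz^{\ell}\le \frac{d}{E}.
$$
Therefore,
$$
\sum_{w\in\mathbb{Z}}N(w)z^w\le (2s+n)d\sigma U\le 3sd\sigma U
<\frac25\,\sigma LU<\sum_{w\in\mathbb{Z}}\sigma Lu_0(w)z^w.
$$
Thus $N(w)<\sigma Lu_0(w)$ for some $w.$ For this $w$ there is a
nonzero polynomial $\Phi$ satisfying all our conditions.

\medskip
It remains to check~\eqref{eqn:ode}. The poles of $\Psi_\nu$ lie among
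the points $-\theta_i$ and $\infty.$ Since $\deg f<nE$ and the $g_j$
vanish at $\infty,$ the order of the pole at $\infty$ is less than
$L+\sigma nE.$ By~\eqref{eqn:parameters}, the number of poles, counted
with multiplicity, is less than
$$
n\ell+L+\sigma nE\le nd\log E+10sd\le sd(\log\sigma-1)\le sk.
$$
But $\Psi_\nu$ has at least $sk$ zeros, so $\Psi_\nu=0.$
\end{proof}

The second lemma bounds the number of $f_\nu$ that satisfy a given
equation. The first step of its proof, the passage to an equation that
can be solved for the highest derivative, is standard in list
decoding; see Kopparty~\cite{Kop} and, for bounds independent of the
size of the field, Jeronimo~\cite{Jer}.

\begin{lemma}
\label{lem:count} Let $1\le d<n\le p$ and $E\le p.$ Let
$\Phi\in K[x,Y_0,\ldots,Y_d]$ be a nonzero polynomial of degree less
than $n$ in each $Y_j.$ Then~\eqref{eqn:ode} holds for at most
$(3n^5E)^{d+1}$ vectors $\nu\in\mathcal{B}.$
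\end{lemma}

\begin{proof}
We regard $\Phi$ as a polynomial in $Y_0,\ldots,Y_d$ over $K(x),$ and
degree means total degree in these variables. Thus
$\deg\Phi\le n^2.$ Write $y_\nu=(f_\nu,g_{1,\nu},\ldots,g_{d,\nu}).$

There are at most $n^{d+1}$ nonzero iterated partial derivatives of
$\Phi$ with respect to the $Y_j,$ including $\Phi$ itself. Given a
solution $\nu,$ choose one of least degree among those that vanish at
$y_\nu,$ and call it $P.$ It has positive degree. Let $Y_j$ be the
variable of largest index that occurs in $P,$ and put
$S=\partial P/\partial Y_j.$ The degree of $P$ in $Y_j$ is less than
$p,$ so $S\ne 0.$ By the minimality of $P,$ the vector $\nu$ belongs
to the set
$$
\mathcal{B}_P=\{\nu\in\mathcal{B}:\, P(y_\nu)=0,\ S(y_\nu)\ne 0\}.
$$
It therefore suffices to prove, for each such $P,$ that
\begin{equation}
\label{eqn:BP} |\mathcal{B}_P|\le (3n^4E)^{d+1}.
\end{equation}

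If $j=0,$ then $f_\nu$ is one of fewer than $n$ roots of $P$ in
$K(x).$ Since $f_\nu$ determines $\nu,$ we get~\eqref{eqn:BP}.

Let $j\ge 1.$ On the ring $K(x)[Y_0,\ldots,Y_j]$ consider the
derivations
$$
D_0=\frac{\partial}{\partial x}+Y_0Y_1\frac{\partial}{\partial Y_0}
-\sum_{i=1}^{j-1}iY_{i+1}\frac{\partial}{\partial Y_i},\qquad
\delta=S\,D_0-(D_0P)\frac{\partial}{\partial Y_j}.
$$
The derivation $\delta$ increases degrees by at most $n^2.$ Extend it
to the ring $\mathcal{R}=K(x)[Y_0,\ldots,Y_j,S^{-1}]$ and put
$D=S^{-1}\delta.$

Let $\nu\in\mathcal{B}_P.$ Differentiating the identity $P(y_\nu)=0$
and using~\eqref{eqn:derivatives}, we get
$$
g_j'=-\frac{(D_0P)(y_\nu)}{S(y_\nu)}.
$$
Hence, by the chain rule,
\begin{equation}
\label{eqn:chain} (DR)(y_\nu)=\bigl(R(y_\nu)\bigr)'\qquad
\text{for all } R\in\mathcal{R},\ \nu\in\mathcal{B}_P.
\end{equation}

For $m\ge 0$ define the vector space over $K(x)$
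$$
V_m=\bigl\{B/S^m:\, B\in K(x)[Y_0,\ldots,Y_j],\ \deg B\le mn^2\bigr\}.
$$
We have $Y_1\in V_1,$ $V_m\subset V_{m+1}$ and
$V_mV_{m'}\subset V_{m+m'}.$ Also $DV_m\subset V_{m+2},$ because
$$
D\Bigl(\frac{B}{S^m}\Bigr)=\frac{S\,\delta B-mB\,\delta S}{S^{m+2}}.
$$
Let $W_m$ be the space of functions $\mathcal{B}_P\to K(x)$ of the
form $\nu\mapsto R(y_\nu)$ with $R\in V_m.$

Since $n\le p,$ it follows from~\eqref{eqn:derivatives}
and~\eqref{eqn:chain} that
$$
g_{m,\nu}=\frac{(-1)^{m-1}}{(m-1)!}\,(D^{m-1}Y_1)(y_\nu),\qquad
1\le m\le n.
$$
So the $n$ functions $\nu\mapsto g_{m,\nu}$ belong to $W_{2n}.$ The
Vandermonde matrix
$$
\bigl((x+\theta_i)^{-m}\bigr)_{1\le m,i\le n}
$$
is invertible over $K(x).$ Hence the coordinate functions
$\nu\mapsto\nu_i\in\F_p$ also belong to $W_{2n}.$ Consequently,
$W_{2n^2E}$ contains every polynomial in $\nu_1,\ldots,\nu_n$ of
degree less than $E$ in each variable. The numbers $0,1,\ldots,E-1$
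are distinct modulo $p,$ so by Lagrange interpolation every function
on $\mathcal{B}_P$ is given by such a polynomial. Therefore,
$$
|\mathcal{B}_P|=\dim W_{2n^2E}\le \dim V_{2n^2E}\le (2n^4E+1)^{d+1},
$$
which proves~\eqref{eqn:BP}.
\end{proof}

We can now deduce Theorem~\ref{thm:main}. Let $G=G(h,A)$ and
$\lambda=n/s\le 1,$ so that $ns/(n+s)=n/(1+\lambda).$ Let $C_0$ be a
sufficiently large absolute constant. If $n\le C_0\log s,$
then~\eqref{eqn:trivial} gives
$$
|G|\ge C_0^{-n}\Bigl(\frac{s}{\log s}\Bigr)^{n}\ge
C_0^{-n}\Bigl(\frac{s}{\log s}\Bigr)^{n/(1+\lambda)},
$$
as required. So we may assume that $n>C_0\log s.$ In particular, both
$n$ and $s$ are large. Put
$$
d=\Bigl\lfloor\frac{n}{\log s}\Bigr\rfloor,\qquad
E=\Bigl\lfloor\Bigl(\frac{s}{e^{13}\log s}\Bigr)^{1/(1+\lambda)}\Bigr\rfloor,
\qquad \sigma=\bigl\lceil e^{11}E^{\lambda}\bigr\rceil.
$$
Then $1\le d<n\le p$ and $1\le E\le s\le p.$ Moreover,
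$$
\sigma nE\le 2e^{11}nE^{1+\lambda}\le \frac{ns}{2\log s}\le sd.
$$
Thus the conditions~\eqref{eqn:parameters} hold. We also have
$$
E^{\lambda}\le s^{\lambda/(1+\lambda)}
=(n/\lambda)^{\lambda/(1+\lambda)}\le n^{1/2}\lambda^{-\lambda}\le
2n^{1/2},
$$
so $\sigma\le n.$ Hence Lemma~\ref{lem:count} applies to the
polynomial given by Lemma~\ref{lem:equation}. It follows that every
fibre of the mapping
\begin{equation}
\label{eqn:map} \mathcal{B}\to K^{A},\qquad
\nu\mapsto \bigl(f_\nu(a)\bigr)_{a\in A}
\end{equation}
has at most
$$
(3n^5E)^{d+1}\le s^{14d}\le e^{14n}
$$
elements.

On the other hand, for each $\nu$ the formula
$$
\chi_\nu(\varphi)=\prod_{i=1}^n\varphi(\theta_i)^{\nu_i}
$$
defines a homomorphism $\chi_\nu:G\to K^*,$ and
$f_\nu(a)=\chi_\nu(x+a).$ A finite abelian group $G$ has at most $|G|$
homomorphisms to $K^*.$ So the mapping~\eqref{eqn:map} takes at most
$|G|$ values, and we conclude that
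$$
|G|\ge e^{-14n}E^n\ge
(2e^{27})^{-n}\Bigl(\frac{s}{\log s}\Bigr)^{n/(1+\lambda)}.
$$

\medskip
{\bf Remark}. The assumption that the ground field is prime was used
only through the inequality $s\le p.$ Thus Theorem~\ref{thm:main}
holds, with the same proof, over every finite field of characteristic
at least $s.$

\section{Proof of Theorem~\ref{thm:line}}

Let $h$ be the minimal polynomial of $\theta.$ It is squarefree, and
it has no roots in $\F_p$ because $n\ge 2.$ We identify
$\F_p[x]/(h)$ with $\F_{p^n}$ by sending $x$ to $\theta.$
Theorem~\ref{thm:main} with $A=\F_p$ gives
$$
|G_\theta|^{1/n}\ge c\Bigl(\frac{p}{\log p}\Bigr)^{1-n/(n+p)}\ge
\frac{c\,p}{p^{n/p}\log p}.
$$
This proves the first assertion with $C=1/c.$

For the second assertion, take
$$
A=\{a\in\F_p:\, \theta+a\in H\},\qquad s=|A|.
$$
We may assume that $s>n\log p.$ Then $s\ge\max\{n,3\}$ and
$$
\Bigl(\frac{s}{\log s}\Bigr)^{n/(n+s)}\le p^{n/s}\le e.
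$$
Since $G(h,A)\subset H,$ Theorem~\ref{thm:main} yields
$$
|H|^{1/n}\ge \frac{c\,s}{e\log s}\ge \frac{c\,s}{e\log p},
$$
that is, $s\ll |H|^{1/n}\log p.$

\section{Proof of Theorem~\ref{thm:order}}

In this section $p\to\infty,$ and the implied constants may depend on
$r.$ The element $\xi=g^r$ has order $n$ in $\F_p^*,$ and
$\theta^p=\theta\cdot\theta^{nr}=\xi\theta.$ Hence $\theta$ has
exactly $n$ conjugates $\xi^i\theta,$ and $|\F_p(\theta)|=p^n=Q.$

Let $\Gamma$ be the group generated by the elements $\theta+g^j,$
$0\le j<r.$ It contains
$$
(\theta+g^j)^{p^i}=\xi^i\,(\theta+g^{j-ri}),\qquad 0\le i<n.
$$
Here $g^{j-ri}$ runs through all of $\F_p^*.$ So the group generated
by $\Gamma$ and $\xi$ contains $\theta+\F_p^*.$ Applying
Theorem~\ref{thm:main} with $s=p-1=rn,$ we get
$$
|\Gamma|\ge \frac{c^n}{n}\Bigl(\frac{p-1}{\log (p-1)}\Bigr)^{nr/(r+1)}
=Q^{r/(r+1)+o(1)}.
$$

Let $M$ be the largest divisor of $|\Gamma|$ all of whose prime
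factors exceed $r^2.$ For a prime $q\le r^2,$ the $q$-adic valuation
satisfies
$$
v_q(p^n-1)\le v_q\bigl(p^{2(q-1)n}-1\bigr)
=v_q\bigl(p^{2(q-1)}-1\bigr)+v_q(n).
$$
Hence $|\Gamma|/M\le p^{O(1)},$ and so $M\ge Q^{r/(r+1)+o(1)}.$

Choose a generator $\omega$ of the cyclic group $\Gamma$ and write
$\theta+g^j=\omega^{m_j}.$ Then
$$
\beta_t=\omega^{\mu(t)},\qquad \mu(t)=m_0+m_1t+\ldots+m_{r-1}t^{r-1}.
$$
Let $q$ be a prime factor of $M.$ The elements $\theta+g^j$ generate
$\Gamma,$ so $q$ does not divide all the $m_j.$ The numbers
$1,2,\ldots,r^2$ are distinct modulo $q,$ and therefore $q$ divides
$\mu(t)$ for at most $r-1$ of them. For each of the other values of
$t,$ the order of $\beta_t$ is divisible by the full power of $q$ in
$M.$ Thus,
$$
\prod_{t=1}^{r^2}\operatorname{ord}\beta_t\ge M^{r^2-r+1}.
$$
Consequently, for some $t,$
$$
\operatorname{ord}\beta_t\ge M^{1-1/r}\ge Q^{(r-1)/(r+1)+o(1)}.
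$$
Since $(r-1)/(r+1)>1-2/r,$ this proves the theorem.

\end{document}
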